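\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\nrd}{nrd}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Pair correlation of singular moduli modulo large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gross and Zagier showed how to factor the discriminant of the Hilbert class polynomial of discriminant $-D$. Only primes $p \leq D$ occur, and their exponents are given by finite arithmetic sums. We determine the size of these exponents. For every large fundamental discriminant and almost all inert primes $p \leq D^{1-\varepsilon}$, the exponent of $p$ is asymptotic to $12h^2/p$, where $h$ is the class number, and so is the number of ordered pairs of singular moduli that are congruent modulo $p$. Thus the reductions of CM elliptic curves have Poissonian pair correlation far beyond the range $p \leq D^{1/2-\varepsilon}$ accessible to the Lindel\"of hypothesis. As an application, we find the variance of these reductions at and beyond the threshold $p \asymp h$ for equidistribution.
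\end{abstract}

\maketitle

\section{Introduction}

\subsection{Congruences between singular moduli}
One of the most striking facts in the theory of complex multiplication, due to Gross and Zagier \cite{GZ}, is that differences of singular moduli are enormous numbers with only small prime factors. Let $-D < -4$ be a fundamental discriminant, let $K = \mathbb{Q}(\sqrt{-D})$ have ring of integers $\OO$, class number $h$ and quadratic character $\chi$, and let $H_D \in \Z[x]$ be the monic polynomial whose roots are the $j$-invariants of the $h$ elliptic curves with complex multiplication by $\OO$. Every prime factor of $\disc H_D$ is at most $D$, and none of them splits in $K$. The exact factorization was found in \cite{GZ} for prime $D$; see \cite{Do, LV} for extensions.

Let $p$ be inert in $K$. The roots of $H_D$ in $\overline{\mathbb{F}}_p$ are then among the $p/12 + O(1)$ supersingular $j$-invariants. For a supersingular curve $E$, let $\nu_p(E)$ be the multiplicity of $j(E)$ as a root, so that
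\[C(p) = \sum_E \nu_p(E)(\nu_p(E) - 1)\]
counts the ordered pairs of distinct singular moduli that are congruent modulo a fixed prime above $p$. If the $h$ reductions behaved like independent random points, we would have
\begin{equation}\label{expect}
C(p) \sim \frac{12h^2}{p}.
\end{equation}
This is the $p$-adic counterpart of the conjecture of Bourgain, Rudnick and Sarnak \cite{BRS} on close pairs of lattice points on a sphere. For that problem they obtain an upper bound of the right order under the generalized Riemann hypothesis.

The established approach to \eqref{expect} is spectral. By a formula of Gross \cite{Gr1}, the error term is essentially a first moment of $L(1/2, f)L(1/2, f \times \chi)$ over the newforms $f$ of weight $2$ and level $p$. Subconvexity then gives equidistribution, and with it \eqref{expect}, when $p$ is a small power of $D$; see Michel \cite{Mi} and Liu--Masri--Young \cite{LMY}. The widest range that we know of in the literature is $p \leq D^{1/6-\varepsilon}$, which comes from the cubic moment of Petrow and Young \cite[Section 1.2]{PY}. The Lindel\"of hypothesis would give $p \leq D^{1/2-\varepsilon}$. No upper bound for $L$-functions can take us past $D^{1/2+\varepsilon}$: there are then more supersingular curves than CM curves, equidistribution fails, and $C(p)$ is smaller than the diagonal term $h$. In this range the Gross--Zagier formula yields the upper bound $C(p) \ll D^{1+\varepsilon}/p$; cf.\ \cite{MR}.

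In this paper we prove \eqref{expect} for almost all inert primes in essentially the whole Gross--Zagier range. We write $\sum_{p \sim P}$ for a sum over the \emph{inert} primes $P/2 < p \leq P$.

\begin{theorem}\label{thm1}
Let $\varepsilon > 0$, let $-D < -4$ be a fundamental discriminant, and let $D^{\varepsilon} \leq P \leq D^{1-\varepsilon}$. Then
\[\sum_{p \sim P} \Bigl| \frac{p\, C(p)}{12h^2} - 1 \Bigr| \ll_{\varepsilon} \frac{P}{\log P} (\log D)^{-1+\varepsilon}.\]
The same bound holds with $v_p(\disc H_D)$ in place of $C(p)$.
\end{theorem}

There is no average over $D$. By \eqref{primes} below, asymptotically half of the primes in $(P/2, P]$ are inert. Hence almost every inert prime up to $D^{1-\varepsilon}$ divides $\disc H_D$, and it does so to the power $(1 + o(1))12h^2/p$.

One of our inputs is very recent: we use the zero-free half-plane for Dirichlet $L$-functions proved in the 2026 preprints \cite{OA} (see also \cite{Li}). It enters only through the estimates of Section \ref{secchar}, and any fixed half-plane $\Re s > 1 - \eta$ would serve equally well. Our method does not give \eqref{expect} for an individual large prime, and it says nothing about triple correlations or about the archimedean problem of \cite{BRS}.

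\subsection{A shifted convolution problem}
Let $r = 1 \ast \chi$ be the ideal counting function of $K$, and let $\eta_{\ell} = (\,\cdot\,, -D)_{\ell}$ be the Hilbert symbol at a prime $\ell$. The sum that governs the Gross--Zagier factorization is
\begin{equation}\label{defS}
S(p) = \sum_{1 \leq m < D/p} \Omega(mp)\, r(m)\, r(D - mp), \qquad \Omega(t) = \prod_{\ell \mid (t, D)} \bigl(1 + \eta_{\ell}(t(t-D))\bigr).
\end{equation}
More precisely, we will see in Lemma \ref{count} that
\begin{equation}\label{gross}
\sum_E |\Aut E|\, \nu_p(E)^2 = 2h + 2S(p).
\end{equation}
This is an awkward shifted convolution sum. The conductor of $r$ and the shift are both equal to $D$, while the length $D/p$ may be as small as $D^{\varepsilon}$. Our main analytic result evaluates it for almost all $p$.

\begin{theorem}\label{thm2}
Let $\varepsilon > 0$ and $2 \leq P \leq D^{1-\varepsilon}$. Then
\[\sum_{p \sim P} \Bigl| \frac{(p-1)S(p)}{12h^2} - 1 \Bigr| \ll_{\varepsilon} \frac{P}{\log P} (\log D)^{-1+\varepsilon}.\]
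\end{theorem}

\subsection{The variance of supersingular reductions}
By the mass formula, $\varpi(E) = 24/((p-1)|\Aut E|)$ is a probability measure on the supersingular curves. The distance of the CM reductions from equidistribution is measured by
\[\Delta(p) = \sum_E \varpi(E) \Bigl( \frac{\nu_p(E)}{h\, \varpi(E)} - 1 \Bigr)^2.\]
For $h$ independent random points with law $\varpi$, the expected value of this quantity is $(p + O(1))/(12h)$.

\begin{cor}\label{cor3}
Let $\varepsilon > 0$ and $2 \leq P \leq D^{1-\varepsilon}$. For all inert primes $p \leq P$ with $O_{\varepsilon}(\pi(P)(\log D)^{-1/3})$ exceptions, we have
\[\Delta(p) = \frac{p-1}{12h} + O\bigl((\log D)^{-1/2}\bigr).\]
\end{cor}

For these primes the variance is Poissonian as soon as $p \gg h$, and $\Delta(p) \to 0$ if and only if $p = o(h)$. In the latter case, by Chebyshev's inequality, almost every supersingular curve lifts to a curve with complex multiplication by $\OO$.

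\subsection{Heuristics}
We finish the introduction with an informal outline of the proof of Theorem \ref{thm2}. Take $D$ prime, so that $\Omega = 1$. If $r(m) \neq 0$, then $\chi(D - mp) = 1$, and hence
\[r(D - mp) \approx 2 \sum_{\substack{b \mid D - mp\\ b \leq \sqrt{D}}} \chi(b).\]
So we must distribute the products $mp \leq D$ in progressions to moduli $b$ of size $\sqrt{D}$. This is exactly where the large sieve stops giving a saving, and none of the variables $m$, $p$, $b$ carries a smooth weight.

The level $p$ enters $r(D - mp)$ only through the product $mp$. Once we sum over $p$, we are free to regroup this product and let another factor play the role of the level. For the Kuznetsov formula, such an exchange between the level and the complementary factor appears in \cite{DI} and \cite[Section 4]{BHKM}. Here we pull a prime $q \leq D^{\delta}$ out of $m$, write $mp = kq$, and apply the Cauchy--Schwarz inequality in $k$. The prime $p$ disappears, which is why its size is immaterial, and we are left with
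\[\sum_k r(D - kq_1)\, r(D - kq_2)\]
for small primes $q_1 \neq q_2$. Poisson summation in $k$ and additive reciprocity turn this into a bilinear form in $b_1, b_2 \asymp \sqrt{D}$ with Kloosterman fractions, in which Duke, Friedlander and Iwaniec \cite{DFI} save a power of $D$ for arbitrary coefficients.

The extraction of a small prime factor is the method of Daboussi and K\'atai \cite{Ka}, which we implement with Ramar\'e's identity. It has been combined with Kloosterman fractions, in order to distribute multiplicative functions in progressions to large moduli, by Green \cite{Gre}, Granville--Shao \cite{GS} and Fouvry--Radziwi{\l}{\l} \cite{FR}. The integers $m$ without a suitable factor $q$ are discarded by a sieve bound of Nair--Tenenbaum type, as used for upper bounds in \cite{BRS}. They are the reason that we save only one power of $\log D$.

\section{Preliminaries}

We may assume that $D$ is large and that $\varepsilon$ is small. We put $\LL = \log D$ and $\LL_2 = \log\log D$. Implied constants may depend on $\varepsilon$. The letters $\ell$, $p$, $q$ denote primes, $(n, a^{\infty})$ is the largest divisor of $n$ composed of primes dividing $a$, and $\mathbb{E}$ denotes the mean value of a periodic function. The Ramanujan sum $R_c(u)$ satisfies $|R_c(u)| \leq (c, u)$.

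\subsection{Character sums}\label{secchar}
By \cite{OA}, no Dirichlet $L$-function vanishes in $\Re s > 11/12$. We record the standard consequences that we need. Littlewood's argument gives $L(s, \psi) \ll (n(2 + |s|))^{o(1)}$ for non-principal $\psi$ modulo $n$ in any fixed smaller half-plane, so by Perron's formula
\begin{equation}\label{charsum}
\sum_{\substack{a \leq x\\ a \equiv a_0 \ (\mathrm{mod}\ v)}} \chi(a) \ll x^{19/20} D^{o(1)}
\end{equation}
uniformly in $a_0$ and $v < D$. To see this, take out the factor $(a_0, v)$ and detect the congruence by characters $\psi$; each $\chi\psi$ is non-principal because $\chi$ has conductor $D$. The explicit formula gives
\begin{equation}\label{primes}
\sum_{\ell \leq x} \chi(\ell) \log \ell \ll x^{11/12} \log^2(Dx).
\end{equation}
Writing $\lambda = L(1, \chi) = \pi h/\sqrt{D}$, we deduce that
\begin{equation}\label{lambda}
\sum_{y < \ell \leq x} \frac{\chi(\ell)}{\ell} \ll 1 \quad (y \geq \LL^{24}), \qquad \LL_2^{-1} \ll \lambda \ll \LL_2.
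\end{equation}

\subsection{Kloosterman fractions}
Let $a$ be a non-zero integer, and let $\alpha$, $\beta$ be sequences supported on $[M/2, M]$ and $[N/2, N]$. The bound of Duke, Friedlander and Iwaniec \cite{DFI} (see also \cite[(1.1)]{BC}) states that for every $\eta > 0$,
\begin{equation}\label{dfi}
\sum_{(m, n) = 1} \alpha_m \beta_n\, e\Bigl(\frac{a\overline{m}}{n}\Bigr) \ll_{\eta} \|\alpha\|_2 \|\beta\|_2\, (|a| + MN)^{3/8} (M + N)^{11/48 + \eta}.
\end{equation}

\subsection{A sieve bound}
Let $f_1, f_2$ be multiplicative functions with $0 \leq f_i \leq \tau^2$, let $p < D$ with $p \nmid D$, and let $D^{\varepsilon/2} \leq x \leq D$. Henriot's uniform version \cite{He} of the Nair--Tenenbaum theorem, applied to the primitive polynomial $T(D - pT)$ of discriminant $D^2$, gives
\begin{equation}\label{henriot}
\sum_{x < m \leq 2x} f_1(m) f_2(|D - mp|) \ll x \Bigl(\frac{D}{\varphi(D)}\Bigr)^{O(1)} \exp\Bigl( \sum_{\ell \leq x} \frac{f_1(\ell) + f_2(\ell) - 2}{\ell} \Bigr).
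\end{equation}

\subsection{The ramified primes}
For $\ell \mid D$, the character $\eta_{\ell}$ of $\mathbb{Q}_{\ell}^{\times}$ has conductor $D\Z_{\ell}$, and its kernel is the group of local norms. In particular,
\begin{equation}\label{auto}
\eta_{\ell}(t(t - D)) = \eta_{\ell}(1 - D/t) = 1 \qquad \text{if } \ell \mid D,\ \ell \nmid t.
\end{equation}
The definition of $\Omega(t)$ makes sense for almost all $t$ in $\Z_D = \prod_{\ell \mid D} \Z_{\ell}$, which we equip with its Haar probability measure.

\begin{lemma}\label{local}
a) We have $\int_{\Z_D} \Omega(t)\, dt = \prod_{\ell \mid D} (1 - \ell^{-2})$.\\
b) Let $p$ be inert, $0 < mp < D$, and $\Omega(mp) r(m) \neq 0$. Write $u = D - mp$ and $u' = u/(u, D^{\infty})$. Then $\chi(u') = 1$.
\end{lemma}

\begin{proof}
a) Let $f = v_{\ell}(D)$. The integral of $\eta_{\ell}(1 - x)$ over $\ell^i \Z_{\ell}$ vanishes for every integer $i \leq f - 1$, and the integrand is $1$ on $\ell^f \Z_{\ell}$. So its mean over $v_{\ell}(x) = i$ is $-1/(\ell - 1)$ for $i = f - 1$ and $0$ for $i < f - 1$. Taking $x = D/t$, we find that only $v_{\ell}(t) = 1$ contributes to
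\[\int_{\ell\Z_{\ell}} \eta_{\ell}(1 - D/t)\, dt = -\frac{\ell^{-1} - \ell^{-2}}{\ell - 1} = -\frac{1}{\ell^2}.\]

b) We apply the product formula to the Hilbert symbols of $-mpu$ and $-D$. The real place contributes $-1$. The primes $\ell \mid D$ contribute $1$, by \eqref{auto} and because $\Omega(mp) \neq 0$. The other primes contribute $\chi(p)\chi(m')\chi(u')$, where $m' = m/(m, D^{\infty})$. Finally, $\chi(p) = -1$, and $r(m) \neq 0$ implies $\chi(m') = 1$.
\end{proof}

Put $Z = \exp(\LL_2^2)$ and $g(t) = (t(D - t), D^{\infty})$. For fixed $B > 0$ and $\sigma = B/\LL_2$, we have $\sum_{\ell \mid D} \ell^{\sigma - 1} \ll_B \log \LL_2$, as one sees by separating the primes $\ell \leq \LL$. Rankin's trick gives
\begin{equation}\label{rankin}
\sum_{\substack{d \mid D^{\infty}\\ d > \sqrt{Z}}} \frac{1}{d} \leq Z^{-\sigma/2} \prod_{\ell \mid D} (1 - \ell^{\sigma - 1})^{-1} \ll_B \LL^{-B/3}.
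\end{equation}
If $g(t) > Z$, then such a $d$ divides $t$ or $D - t$. Hence the $t$ with $g(t) > Z$ have density $O_B(\LL^{-B})$ for every $B$, both in $[1, D)$ and in $\Z_D$. For the remaining $t$, the ramified primes can be described by functions of small period.

\begin{lemma}\label{periodic}
There are at most $Z^4$ pairs $(\theta_i, d_i)$ with the following properties. Each $d_i \leq Z$ is a positive integer. Each $\theta_i$ is a real function bounded by $Z$, with a period $s_i \mid D^{\infty}$, $s_i \leq Z^4$. For $t \in \Z_D$ we have $\sum_i |\theta_i(t)| \leq 4^{\omega((t, D))}$, and if $g(t) \leq Z$, then
\[\sum_i \theta_i(t)\, \Phi(d_i) = \Omega(t)\, \Phi((D - t, D^{\infty}))\]
for every function $\Phi$ on $\mathbb{N}$.
\end{lemma}

\begin{proof}
The index $i$ runs over the quadruples $(a, b, g, d)$ such that $ab$ is a squarefree divisor of $D$, $a \mid g$, $d \mid g \mid a^{\infty}$, and $bg \leq Z$. We put $d_i = d$ and
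\[\theta_i(t) = \mu(b) \prod_{\ell \mid a} \bigl(1 + \eta_{\ell}(t(t - D))\bigr)\]
if $ab \mid t$, $(t(D - t), a^{\infty}) = g$ and $(D - t, a^{\infty}) = d$, and $\theta_i(t) = 0$ otherwise. This function has period $a^3bg$. Since $t$ and $a$ determine $g$ and $d$, the stated bounds follow. Every non-zero term has $bg \mid g(t)$, so the restriction $bg \leq Z$ is void if $g(t) \leq Z$. The sum over $b$ then forces $a$ to be the radical of $(t, D)$, which gives the identity.
\end{proof}

\subsection{Counting isomorphisms}\label{seciso}
Let $p$ be inert, and let $\mathcal{W}$ be the ring of Witt vectors of $\overline{\mathbb{F}}_p$. We recall some facts from the theory of complex multiplication; see \cite{GZ, Gr2} and \cite[Section 7]{Co}. Fix an elliptic curve $E_0/\mathcal{W}$ with complex multiplication by $\OO$. The endomorphism ring of its reduction is a maximal order $\RR \supset \OO$ in the quaternion algebra $\mathbf{B}$ ramified at $p$ and $\infty$. As $\fa$ runs over representatives of the ideal classes, the $j$-invariants of the curves $E_{\fa} = \fa \otimes_{\OO} E_0$ run over the roots of $H_D$, and
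\begin{equation}\label{hom}
\Hom_{\mathcal{W}/p^n}(E_{\fa}, E_{\fb}) = \fb(\OO + p^{n-1}\RR)\fa^{-1}, \qquad \deg x = \nrd(x) \frac{N\fa}{N\fb}.
\end{equation}

Write $\mathbf{B} = K \oplus \mathbf{B}^-$, where $y\alpha = \overline{\alpha}y$ for $y \in \mathbf{B}^-$ and $\alpha \in K$. For $x = x^+ + x^-$ in $\mathbf{B}^{\times}$ put
\[t(x) = D\, \frac{\nrd(x^-)}{\nrd(x)}.\]
This does not change when $x$ is multiplied on either side by $K^{\times}$. Let $I(t)$ be the number of triples $([\fa], [\fb], x)$, where $x$ is an isomorphism $E_{\fa} \to E_{\fb}$ over $\overline{\mathbb{F}}_p$ with $t(x) = t$. The next lemma implies \eqref{gross}. It is due to Gross and Zagier \cite{GZ, Gr1} for prime $D$, and we claim no novelty for it. We include a proof because we need this form of it for all fundamental discriminants.

\begin{lemma}\label{count}
We have $I(0) = 2h$, and $t(x) = 0$ occurs only for $[\fa] = [\fb]$. If $t$ is a multiple of $p$ in $(0, D)$, then $I(t) = 2\,\Omega(t)\, r(t/p)\, r(D - t)$. For all other $t$, we have $I(t) = 0$.
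\end{lemma}

\begin{proof}
We first describe $\RR$. Let $J = \RR \cap \mathbf{B}^-$, and write $\OO = \Z[\xi]$ with $\xi - \overline{\xi} = \sqrt{-D}$. Since $\xi x - x\xi = \sqrt{-D}\, x^-$, every $x \in \RR$ satisfies
\begin{equation}\label{split}
\sqrt{-D}\, x = \alpha + y, \qquad \alpha \in \OO, \quad y \in J.
\end{equation}
Thus $\RR_{\ell} = \OO_{\ell} \oplus J_{\ell}$ for $\ell \nmid D$. For $\ell \neq p$ we can identify $\RR_{\ell}$ with $\End_{\Z_{\ell}}(\OO_{\ell})$. Then $J_{\ell} = \OO_{\ell}\sigma$, where $\sigma$ is conjugation and $\nrd \sigma = -1$. As $\sigma$ is trivial modulo $\mathfrak{d} = \sqrt{-D}\, \OO_{\ell}$, we obtain
\begin{equation}\label{glue}
\sqrt{-D}\, \RR_{\ell} = \{\alpha + \beta\sigma : \alpha, \beta \in \OO_{\ell},\ \alpha + \beta \in \mathfrak{d}\}.
\end{equation}
The module $J_p$ is generated by a uniformizer of $\mathbf{B}_p$. Writing $J = \mathfrak{j}y_0$ with a fractional ideal $\mathfrak{j}$, we conclude that
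\begin{equation}\label{normj}
N\mathfrak{j} \cdot \nrd y_0 = p, \qquad \eta_{\ell}(N\mathfrak{j}) = \eta_{\ell}(-p) \quad (\ell \mid D).
\end{equation}

For $\ell \mid D$, let $\pi$ be a uniformizer of $\OO_{\ell}$ and $\epsilon = \overline{\pi}/\pi$. The order $\pi\RR_{\ell}\pi^{-1}$ is described by \eqref{glue} with the condition $\alpha + \epsilon\beta \in \mathfrak{d}$. We claim that if $N\alpha \equiv N\beta \pmod{D}$, then exactly one of the conditions
\begin{equation}\label{two}
\alpha + \beta \in \mathfrak{d}, \qquad \alpha + \epsilon\beta \in \mathfrak{d}
\end{equation}
holds when $\alpha$ is a unit, and both hold otherwise. Since $\epsilon - 1$ generates $\pi^{-1}\mathfrak{d}$, multiplication by $\epsilon$ on $\OO_{\ell}/\mathfrak{d}$ fixes every non-unit and moves every unit, and it preserves norms. So it suffices to check that the norm $\OO_{\ell}/\mathfrak{d} \to \Z_{\ell}/D\Z_{\ell}$ is injective on non-units and two-to-one on units. For odd $\ell$, it is the squaring map of $\mathbb{F}_{\ell}$. For $\ell = 2$, put $d = -D/4$. If $d \equiv 3 \pmod 4$, the classes $0, 1 + \sqrt{d}, 1, \sqrt{d}$ have norms $0, 2, 1, 1$ modulo $4$. If $d \equiv 2 \pmod 4$, the classes $0, 2, \sqrt{d}, 2 + \sqrt{d}, \pm 1, \pm 1 + \sqrt{d}$ have norms $0, 4, -d, 4 - d, 1, 1 - d$ modulo $8$. This proves the claim.

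We now count. An isomorphism with $t(x) = 0$ is a generator of $\fb\fa^{-1}$, which gives the first assertion. Let $t \neq 0$, and choose the representatives $\fa, \fb$ coprime to $D$. Consider the quadruples $(\fa, \fb, \alpha, \gamma)$ with $\alpha \in \fb\fa^{-1}$ and $\gamma \in \fb\overline{\fa}^{-1}\mathfrak{j}$ for which $x = (\sqrt{-D})^{-1}(\alpha + \gamma y_0)$ has reduced norm $N\fb/N\fa$ and $t(x) = t$. In terms of the integral ideals $\mathfrak{u} = \alpha\fa\fb^{-1}$ and $\mathfrak{m} = \gamma\overline{\fa}(\fb\mathfrak{j})^{-1}$, these two conditions read
\[p\, N\mathfrak{m} = t, \qquad N\mathfrak{u} = D - t.\]
Hence $t$ is a multiple of $p$ in $(0, D)$, and there are $r(t/p) r(D - t)$ choices for $\mathfrak{m}$ and $\mathfrak{u}$. The classes must satisfy $[\fa][\fb]^{-1} = [\mathfrak{u}]$ and $[\fa\fb]^{-1} = [\mathfrak{m}\mathfrak{j}]$. This system has $2^{\omega(D) - 1}$ solutions if $[\mathfrak{u}\mathfrak{m}\mathfrak{j}]$ is a square, and none otherwise, and each solution gives four pairs $(\alpha, \gamma)$. By genus theory and \eqref{normj}, the class $[\mathfrak{u}\mathfrak{m}\mathfrak{j}]$ is a square if and only if $\eta_{\ell}(t(t - D)) = 1$ for all $\ell \mid D$. By \eqref{auto}, this means that $\Omega(t) \neq 0$, and then $\Omega(t) = 2^{\omega((t, D))}$.

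It remains to impose the congruences in \eqref{glue}. Let $\mathfrak{e}$ run over the $2^{\omega(D)}$ products of distinct ramified prime ideals. For each $\mathfrak{e}$ we may compute $I(t)$ with the representatives $\mathfrak{e}\fa$, $\mathfrak{e}\fb$. By the claim about \eqref{two}, the element $x$ attached to a quadruple lies in $\mathfrak{e}\fb\RR(\mathfrak{e}\fa)^{-1}$ for exactly $2^{\omega((t, D))}$ of the $\mathfrak{e}$. Averaging over $\mathfrak{e}$, we get
\[I(t) = 2^{-\omega(D)} \cdot 4 \cdot 2^{\omega(D) - 1}\, \Omega(t)\, r(t/p)\, r(D - t).\qedhere\]
\end{proof}

For example, if $D = 40$ and $p = 3$, then $h = 2$ and $S(3) = 22$. There is one supersingular curve, it has $12$ automorphisms, and both sides of \eqref{gross} equal $48$.

\section{Proof of Theorem \ref{thm2}}

\subsection{The set-up}
We work with the parameters
\[Z = \exp(\LL_2^2), \qquad Y = \exp(\LL_2^3), \qquad X = D^{\delta},\]
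where $0 < \delta \leq \varepsilon/2$ is a sufficiently small constant. Each of $\LL, Z, Y, X$ is larger than any fixed power of the preceding one. We call a quantity \emph{negligible} if it is $O_B(D\LL^{-B})$ for every $B$. By \eqref{lambda}, it suffices to prove
\begin{equation}\label{goal}
\sum_{p \sim P} \Bigl| S(p) - \frac{12h^2}{p - 1} \Bigr| \ll \frac{D\LL_2^{O(1)}}{\LL \log P}.
\end{equation}

Let $w$ be a smooth function supported on $[1/Z, 1 - 1/Z]$ and equal to $1$ on $[2/Z, 1 - 2/Z]$, with total variation $2$ and $w^{(j)} \ll_j Z^j$. Let $\mathcal{T}$ be the set of integers $1 \leq t < D$ such that $w(t/D) \neq 1$, or $g(t) > Z$, or $q^2 \mid t$ for some prime $q > Y$. By \eqref{rankin}, its cardinality is negligible. H\"older's inequality and the standard bounds for moments of $\tau$ show that for fixed $A$,
\begin{equation}\label{sparse}
\sum_{t \in \mathcal{T}} \bigl(\LL\, \tau(t)\, \tau(D - t)\bigr)^A \quad \text{is negligible.}
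\end{equation}
All our summands will be bounded by expressions of this shape, and each $t$ has at most $\tau(t)$ representations as $mp$. We may therefore insert or delete the terms with $mp \in \mathcal{T}$ at will.

Fix a smooth non-increasing function $V$ on $(0, \infty)$ with $V(x) + V(1/x) = 1$ and $V(x) = 0$ for $x \geq 2$. In the situation of Lemma \ref{local}b), we have $r(u) = r(u')$ and $\chi(u'/b) = \chi(b)$ for $b \mid u'$. Hence
\begin{equation}\label{hyperbola}
r(u) = 2 \sum_{b \mid u} \chi(b) V\bigl(b\sqrt{d/u}\bigr), \qquad d = (u, D^{\infty}).
\end{equation}
We split the expansion $\one_{b \mid u} = b^{-1} \sum_{c \mid b} R_c(u)$ at $c = Y$, and define
\[\phi_b(u) = \one_{b \mid u} - \frac{1}{b} \sum_{\substack{c \mid b\\ c \leq Y}} R_c(u) = \frac{1}{b} \sum_{\substack{c \mid b\\ c > Y}} R_c(u),\]
\[\rho^{\sharp}(u) = 2\lambda \sum_{c \leq Y} \frac{\chi(c) R_c(u)}{c}, \qquad \rho^{\flat}(u, d) = 2 \sum_b \chi(b) V\bigl(b\sqrt{d/u}\bigr) \phi_b(u).\]
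For $u \geq D/Z$, $d \leq Z$ and $c \leq Y$, it follows from \eqref{charsum} that
\[\sum_a \frac{\chi(a)}{a} V\bigl(ac\sqrt{d/u}\bigr) = \lambda + O(D^{-1/40 + o(1)}).\]
So the right-hand side of \eqref{hyperbola} equals $\rho^{\sharp}(u) + \rho^{\flat}(u, d) + O(D^{-1/40 + o(1)})$. Let $\tau_Y(u)$ be the number of divisors of $u$ with no prime factor exceeding $Y$. For $1 \leq u < D$, we have
\begin{equation}\label{trivial}
\rho^{\sharp}(u) \ll \LL_2^4\, \tau_Y(u), \qquad \rho^{\flat}(u, d) \ll \LL^2 \tau(u).
\end{equation}

With the notation of Lemma \ref{periodic}, put
\[G(t) = w(t/D) \sum_i \theta_i(t)\, \rho^{\sharp}(D - t), \qquad F(t) = w(t/D) \sum_i \theta_i(t)\, \rho^{\flat}(D - t, d_i).\]
Both functions are supported on $0 < t < D$ and are $O(\LL^2 \tau(t)^2 \tau(D - t))$. We have shown that
\begin{equation}\label{decomp}
\Omega(t)\, r(m)\, r(D - t) = r(m) G(t) + r(m) F(t) + O(D^{-1/50})
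\end{equation}
for $t = mp < D$ outside $\mathcal{T}$. Let $\mathcal{Q}$ be the set of primes in $(Y, X]$ that do not divide $D$, and let $\mathcal{B}$ be the set of positive integers with no prime factor in $\mathcal{Q}$. Up to an error whose absolute values have negligible sum over $p$, we can replace $S(p)$ by $S_1(p) + S_2(p) + S_3(p)$, where
\[S_1(p) = \sum_m r(m) G(mp), \quad S_2(p) = \sum_{m \in \mathcal{B}} r(m) F(mp), \quad S_3(p) = \sum_{m \notin \mathcal{B}} r(m) F(mp).\]

\subsection{The main term}
Let $M = D/p \geq D^{\varepsilon}$, and let $\Phi$ be a function bounded by $Y^2$ with a period $v \leq Y^2$. We claim that
\begin{equation}\label{typeI}
\sum_m w(m/M)\, r(m)\, \Phi(m) = M \int_0^1 w(x)\, dx\, \sum_{a = 1}^{\infty} \frac{\chi(a)}{a}\, \mathbb{E}_b\, \Phi(ab) + O(M^{39/40} D^{o(1)}).
\end{equation}
Indeed, open $r(m) = \sum_{ab = m} \chi(a)$. For $a \leq \sqrt{M}$, we sum over $b$ in residue classes modulo $v$, with an error $O(Y^4)$ for each $a$. For $a > \sqrt{M}$, we sum over $a$ in residue classes by \eqref{charsum} and partial summation, which gives $D^{o(1)} \sum_{b \leq \sqrt{M}} (M/b)^{19/20}$. The tail $a > \sqrt{M}$ of the series in \eqref{typeI} is $O(M^{-1/40} D^{o(1)})$, again by \eqref{charsum}.

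We apply this to $\Phi(m) = \theta_i(mp) R_c(D - mp)$. Only $a$ and $c$ coprime to $D$ matter, and for these the Chinese remainder theorem gives
\[\mathbb{E}_b\, \Phi(ab) = \mu(c)\, \one_{c \mid ap}\, \mathbb{E}\,\theta_i.\]
On $\Z_D$, the functions $\sum_i \theta_i$ and $\Omega$ agree outside a set of measure $O_B(\LL^{-B})$. Both are bounded by $4^{\omega((t, D))}$, whose mean square is $\prod_{\ell \mid D}(1 + 15/\ell) \ll \LL$. By Lemma \ref{local}a),
\[\sum_i \mathbb{E}\,\theta_i = \prod_{\ell \mid D} (1 - \ell^{-2}) + O_B(\LL^{-B}).\]
With $c' = c/(c, p)$, the remaining sums are
\begin{align*}
\sum_{c \leq Y} \frac{\mu(c)\chi(c)}{c} \sum_{a \equiv 0 \ (\mathrm{mod}\ c')} \frac{\chi(a)}{a} &= \lambda \sum_{c \leq Y} \frac{\mu(c)\chi(cc')}{cc'}\\
&= \lambda \Bigl(1 + \frac{1}{p}\Bigr) \prod_{\ell \nmid pD} (1 - \ell^{-2}) + O\Bigl(\frac{\lambda}{Y}\Bigr).
\end{align*}
Since $\lambda^2 D = \pi^2 h^2$, we arrive at
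\begin{equation}\label{S1}
S_1(p) = \frac{2\lambda^2 D}{p\, \zeta(2)} \cdot \frac{1 + p^{-1}}{1 - p^{-2}} + O_B\Bigl(\frac{D}{p\LL^B}\Bigr) = \frac{12h^2}{p - 1} + O_B\Bigl(\frac{D}{p\LL^B}\Bigr).
\end{equation}

\subsection{The sifted integers}
Let $f_1(m) = 2^{\omega((m, D))} r(m) \one_{\mathcal{B}}(m)$, which is multiplicative. For $t = mp < D$ outside $\mathcal{T}$ we have $G(t) = \Omega(t)\rho^{\sharp}(D - t)$. If also $m \in \mathcal{B}$, then \eqref{trivial} and \eqref{decomp} give
\[r(m) F(mp) \ll f_1(m) \bigl( r(D - mp) + \LL_2^4\, \tau_Y(D - mp) \bigr) + D^{-1/50}.\]
The terms $m \leq D^{\varepsilon/2}$ contribute $O(PD^{\varepsilon/2 + o(1)})$ in total, which is negligible. To the others we apply \eqref{henriot} in dyadic ranges, with $f_2 = r$ and with $f_2 = \tau_Y$. Note that $D/\varphi(D) \ll \LL_2$. In the sum over $\ell$, the primes $\ell \leq Y$ and $\ell \mid D$ contribute $O(\log \LL_2)$, and the primes $\ell > X$ contribute $O(1)$. For $\ell \in \mathcal{Q}$ we have $f_1(\ell) = 0$, so by \eqref{lambda} these primes contribute $-\log(\log X/\log Y) + O(1)$. Therefore
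\begin{equation}\label{S2}
\sum_{p \sim P} |S_2(p)| \ll \frac{D\LL_2^{O(1)}}{\LL \log P}.
\end{equation}

\subsection{Switching the level}
In view of \eqref{S1} and \eqref{S2}, it remains to show that $\sum_{p \sim P} |S_3(p)|$ is negligible. Let $\omega_{\mathcal{Q}}(n)$ be the number of primes in $\mathcal{Q}$ that divide $n$. If $m$ is not divisible by the square of a prime in $\mathcal{Q}$, then Ramar\'e's identity reads
\[r(m) \one_{m \notin \mathcal{B}} = \sum_{\substack{m = nq\\ q \in \mathcal{Q}}} \frac{r(n) r(q)}{1 + \omega_{\mathcal{Q}}(n)}.\]
By \eqref{sparse} we may use it for all $m$. We put $k = np$ and note that $\sum_{np = k} r(n) \leq \tau_3(k)$. It then suffices to prove, for $Y \leq Q \leq X$, that
\[U = \sum_{k \leq D/Q} \tau_3(k) \Bigl| \sum_{q \in \mathcal{Q} \cap (Q, 2Q]} r(q) F(kq) \Bigr|\]
is negligible. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cauchy}
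U^2 \ll \frac{D\LL^8}{Q} \sum_{q_1, q_2 \in \mathcal{Q} \cap (Q, 2Q]} \Bigl| \sum_k F(kq_1) F(kq_2) \Bigr|.
\end{equation}
The terms $q_1 = q_2$ of the double sum add up to at most $\sum_t \omega(t) F(t)^2 \ll D\LL^{O(1)}$. In the next two subsections we show that for $q_1 \neq q_2$,
\begin{equation}\label{corr}
\sum_k F(kq_1) F(kq_2) \ll \frac{D Z^{O(1)}}{QY}\, \tau(|q_1 - q_2|).
\end{equation}
This gives $U^2 \ll D^2 Z^{O(1)}/Y$, so that $U$ is negligible, as required.

\subsection{Poisson summation}
We insert the definition of $F$ into \eqref{corr} and split $k$ into residue classes modulo the product of the periods of the two functions $\theta_i$. At the cost of a factor $Z^{O(1)}$, it is enough to bound
\[T = \sum_{b_1, b_2} \chi(b_1b_2) \sum_{k \equiv k_0 \ (\mathrm{mod}\ s)} W(k)\, \phi_{b_1}(D - kq_1)\, \phi_{b_2}(D - kq_2)\]
for fixed $k_0$, fixed $s \mid D^{\infty}$ with $s \leq Z^8$, and fixed $d_1, d_2 \leq Z$, where
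\[W(x) = \prod_{i = 1}^2 w\Bigl(\frac{xq_i}{D}\Bigr) V\Bigl( b_i \sqrt{\frac{d_i}{D - xq_i}} \Bigr).\]
We may assume that $b_i \leq 2\sqrt{D}$ and $(b_i, D) = 1$; in particular, $(b_i, s) = 1$. The function $W$ is supported on $[0, D/Q]$, has total variation $O(1)$, and satisfies $W^{(j)} \ll_j (QZ/D)^j$. Thus
\begin{equation}\label{decay}
\widehat{W}(y) \ll_j \frac{D}{Q} \Bigl( 1 + \frac{|y|D}{QZ} \Bigr)^{-j}.
\end{equation}
We apply Poisson summation in $k$ and write $T = T_0 + T_1$, where $T_0$ is the contribution of the zero frequency. Then
\[T_0 \ll \frac{D}{Q} \sum_{b_1, b_2} \frac{1}{b_1b_2} \sum_{\substack{c_1 \mid b_1,\ c_2 \mid b_2\\ c_1, c_2 > Y}} \bigl| \mathbb{E}_k\, R_{c_1}(D - kq_1) R_{c_2}(D - kq_2) \bigr|.\]
The mean value factors over primes. At a prime $\ell \nmid q_1q_2$, it vanishes unless $c_1$ and $c_2$ contain the same power $\ell^a$, and it then equals $R_{\ell^a}(q_1 - q_2)$. At $\ell = q_1$, the first factor is the constant $R_{\ell^a}(D - kq_1) = \mu(\ell^a)$, and the second has mean zero unless $q_1 \nmid c_2$. The prime $q_2$ is symmetric. So only the terms $c_i = e_ic$ with $e_i \in \{1, q_i\}$ survive, and the mean value is at most $(c, q_1 - q_2)$ in absolute value. In each such term, $c > Y$ or $e_1e_2 > Y$. Hence
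\begin{equation}\label{T0}
T_0 \ll \frac{D\LL^2}{Q} \Bigl( \sum_{c > Y} \frac{(c, q_1 - q_2)}{c^2} + \frac{1}{Y} \sum_{c \geq 1} \frac{(c, q_1 - q_2)}{c^2} \Bigr) \ll \frac{D\LL^2}{QY}\, \tau(|q_1 - q_2|).
\end{equation}

For $T_1$ we use the first expression for $\phi_b$ and multiply out. A term that contains a Ramanujan sum has a period at most $2sY\sqrt{D}$ in $k$, so by \eqref{decay} the non-zero frequencies of all these terms contribute $O(1)$. We are left with
\[T_1 = \sum_{b_1, b_2} \chi(b_1b_2)\, \mathcal{E}(b_1, b_2) + O(1).\]
Here $\mathcal{E}(b_1, b_2)$ is the sum of $W(k)$ over the solutions of
\begin{equation}\label{system}
k \equiv k_0 \ (\mathrm{mod}\ s), \qquad kq_1 \equiv D \ (\mathrm{mod}\ b_1), \qquad kq_2 \equiv D \ (\mathrm{mod}\ b_2),
\end{equation}
minus $\widehat{W}(0)$ times the density of these solutions.

\subsection{Reciprocity}
The system \eqref{system} is either insoluble or defines one residue class, so $\mathcal{E}(b_1, b_2) \ll 1$. Put $n = q_1q_2|q_1 - q_2| \leq X^3$, and write $b_i = f_im_i$ with $f_i = (b_i, n^{\infty})$, so that $(m_i, nD) = 1$. The pairs with $\max(f_1, f_2) > X^4$ contribute
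\begin{equation}\label{largef}
\ll D \sum_{\substack{f \mid n^{\infty}\\ f > X^4}} \frac{1}{f} \leq \frac{D}{X^2} \prod_{\ell \mid n} (1 - \ell^{-1/2})^{-1} \ll \frac{D}{X^{3/2}}.
\end{equation}

Now fix $f_1, f_2 \leq X^4$. We may assume that the congruences \eqref{system} modulo $s$, $f_1$ and $f_2$ are consistent. They then define a class $k_1$ modulo $v = s[f_1, f_2] \leq X^9$, which does not depend on $m_1, m_2$. If the whole system has a solution $k$, a common prime factor of $m_1$ and $m_2$ divides $k(q_1 - q_2)$, hence $k$, hence $D$, which is impossible. So the system is soluble if and only if $(m_1, m_2) = 1$, and in that case
\[\mathcal{E}(b_1, b_2) = \frac{1}{vm_1m_2} \sum_{a \neq 0} e(a\vartheta) \int_{\mathbb{R}} W(x)\, e\Bigl( -\frac{ax}{vm_1m_2} \Bigr) dx,\]
where
\[\vartheta = \frac{k_1\overline{m_1m_2}}{v} + \frac{D\,\overline{q_1vm_2}}{m_1} + \frac{D\,\overline{q_2vm_1}}{m_2}.\]
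Let $z = vq_1q_2 \leq X^{11}$. The last two fractions equal $Dq_2\overline{zm_2}/m_1$ and $Dq_1\overline{zm_1}/m_2$ modulo $1$. From the reciprocity formula
\[\frac{\overline{zm_2}}{m_1} + \frac{\overline{zm_1}}{m_2} + \frac{\overline{m_1m_2}}{z} \equiv \frac{1}{zm_1m_2} \pmod{1},\]
we obtain
\begin{equation}\label{phase}
\vartheta \equiv \frac{D(q_1 - q_2)\overline{zm_1}}{m_2} + \frac{D}{q_1vm_1m_2} + \Bigl( \frac{k_1\overline{m_1m_2}}{v} - \frac{Dq_2\overline{m_1m_2}}{z} \Bigr) \pmod{1}.
\end{equation}

We split the variables into dyadic ranges $m_i \asymp M_i \ll \sqrt{D}$. Since $QZ \leq X^{3/2}$, the bound \eqref{decay} allows us to restrict to $M_1M_2 \gg DX^{-11}$ and $0 < |a| \leq 4X^{11}$, at the cost of an error $O(1)$. We fix $a$ and $x$, and we fix the classes of $m_1$ and $m_2$ modulo $z$, so that the bracket in \eqref{phase} is constant. The smooth factor
\[\frac{1}{vm_1m_2}\, e\Bigl( \frac{a(D/q_1 - x)}{vm_1m_2} \Bigr)\]
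has size $O(X^{11}/D)$ and phase $O(X^{22})$, so partial summation in $m_1$ and $m_2$ replaces it by $X^{O(1)}/D$. For fixed $x$, the weight $\chi(b_1b_2)W(x)$ is a function of $m_1$ times a function of $m_2$. What remains is therefore a sum
\[\sum_{(zm_1, m_2) = 1} \alpha(m_1)\beta(m_2)\, e\Bigl( \frac{aD(q_1 - q_2)\overline{zm_1}}{m_2} \Bigr)\]
with $|\alpha|, |\beta| \leq 1$. The numerator $aD(q_1 - q_2)$ is non-zero and $O(DX^{12})$. By \eqref{dfi}, applied to the variables $zm_1$ and $m_2$, this sum is
\[\ll X^{O(1)} D^{\frac{1}{2} + \frac{3}{8} + \frac{11}{96} + o(1)} \ll X^{O(1)} D^{99/100}.\]
We integrate over $0 \leq x \leq D$, sum over the fixed parameters, and add \eqref{largef}. This gives
\[T_1 \ll X^{A} D^{99/100} + DX^{-3/2}\]
with an absolute constant $A$. If $\delta$ is small enough, the right-hand side is $O(DX^{-3/2})$, and hence $O(D/(QY))$. Together with \eqref{T0}, this proves \eqref{corr}. The bound \eqref{goal}, and with it Theorem \ref{thm2}, follows.

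\section{Applications}

\subsection{Proof of Theorem \ref{thm1}}
Here $D^{\varepsilon}/2 < p \leq D^{1-\varepsilon}$, so in particular $p \geq 5$. We first show that the two curves with extra automorphisms play no role.

\begin{lemma}\label{special}
If $E$ is supersingular and $j(E) \in \{0, 1728\}$, then
\[\nu_p(E) \ll D^{o(1)} \bigl(1 + \sqrt{D}/p\bigr).\]
\end{lemma}

\begin{proof}
For each class $[\fa]$ such that $E_{\fa}$ reduces to $E$, choose an isomorphism, and transport $\sqrt{-D}$ to an element $x_{\fa} \in \End E$ of trace $0$ and reduced norm $D$. Distinct classes give distinct elements, since an isomorphism that commutes with $\sqrt{-D}$ has $t = 0$ in Lemma \ref{count}.

The ring $\End E$ contains the quadratic order $\OO'$ of discriminant $-d \in \{-3, -4\}$, which has class number one and in which $p$ is inert. The derivations of \eqref{split} and of the first identity in \eqref{normj} apply to $\OO'$ as well. They give $\sqrt{-d}\, x_{\fa} = a + \gamma y_0$, where $a, \gamma \in \OO'$ and $y_0$ is a fixed element of reduced norm $p$. As $x_{\fa}$ has trace $0$, we have $a \in \Z$, and taking norms gives
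\[dD = a^2 + p\, N\gamma.\]
There are $O(1 + \sqrt{D}/p)$ possibilities for $a$, and for each of them there are $O(D^{o(1)})$ possibilities for $\gamma$.
\end{proof}

All other curves have $|\Aut E| = 2$. Since $\sum_E \nu_p(E) = h$, it follows from \eqref{gross} and Lemma \ref{special} that
\begin{equation}\label{CS}
C(p) = S(p) + O\bigl( D^{o(1)} (1 + D/p^2) \bigr).
\end{equation}
By \eqref{lambda}, the error term is $O(D^{-\varepsilon/2} h^2/p)$. The first assertion of Theorem \ref{thm1} now follows from Theorem \ref{thm2}.

For the second assertion we use the formula
\[v_p\bigl(j(E_{\fa}) - j(E_{\fb})\bigr) = \frac{1}{2} \sum_{n \geq 1} \bigl| \Iso_{\mathcal{W}/p^n}(E_{\fa}, E_{\fb}) \bigr|\]
of Gross and Zagier \cite[Proposition 2.3]{GZ}. Its sum over all $[\fa] \neq [\fb]$ is $v_p(\disc H_D)$. The terms $n = 1$ contribute $\frac{1}{2} \sum_E |\Aut E|\, \nu_p(E)(\nu_p(E) - 1)$, which by Lemma \ref{special} equals $C(p)$ up to the error term in \eqref{CS}. By \eqref{hom}, an isomorphism $x$ over $\mathcal{W}/p^n$ satisfies $p^{2n-1} \mid t(x)$, and $t(x) \neq 0$ because the classes are distinct. By Lemma \ref{count}, the terms $n \geq 2$ contribute $O(D^{1 + o(1)}/p^3)$. So \eqref{CS} also holds with $v_p(\disc H_D)$ in place of $C(p)$, and the proof is complete.

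\subsection{Proof of Corollary \ref{cor3}}
Expanding the square and using \eqref{gross}, we find
\[\Delta(p) = \frac{p - 1}{24h^2} \sum_E |\Aut E|\, \nu_p(E)^2 - 1 = \frac{p - 1}{12h} + \Bigl( \frac{(p - 1)S(p)}{12h^2} - 1 \Bigr).\]
We may assume that $\varepsilon \leq 1/6$. By Theorem \ref{thm2} and a dyadic decomposition, the sum of the absolute value of the bracket over all inert $p \leq P$ is $O(\pi(P)\LL^{-5/6})$. Hence it exceeds $\LL^{-1/2}$ for only $O(\pi(P)\LL^{-1/3})$ of these primes.

\end{document}
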